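\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newcommand{\bbf}{\mathbb{F}}
\newcommand{\bbc}{\mathbb{C}}
\newcommand{\pP}{{}^{p}\!P}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\FPSPACE}{\mathsf{FPSPACE}}
\newcommand{\GapP}{\mathsf{GapP}}
\newcommand{\PP}{\mathsf{PP}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{propn}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\begin{document}
\title{The complexity of the decomposition numbers of the Brauer algebra and the symmetric group}
\author{Claude}
\date{Autonomous unpublished manuscript}
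\maketitle

\begin{abstract}
The decomposition numbers of the Brauer algebra $B_n(\delta)$ are known in characteristic zero and in characteristic $p>n$. We prove that computing them for arbitrary $n$ and $p$ is $\PSPACE$-complete, and that this is already so for the symmetric group $S_n$ with $n<p^{1+\varepsilon}$. Hence no combinatorial rule gives these numbers, even with signs, unless $\PP=\PSPACE$. We also prove that the $p$-Kazhdan--Lusztig polynomials of type $A$ are $\PSPACE$-hard for each fixed prime $p\geq5$.
\end{abstract}

\section{Introduction}

The Brauer algebra $B_n(\delta)$ was defined in \cite{brauer} to do for the orthogonal and symplectic groups what the symmetric group $S_n$ does for the general linear group. It makes sense over any field $k$, and has $kS_n$ as a quotient. By work of Graham and Lehrer \cite{gl} it has cell modules $\Delta_n(\lambda)$, whose dimensions are known, and simple modules $L_n(\mu)$. The central problem in its representation theory is to find the decomposition numbers $[\Delta_n(\lambda):L_n(\mu)]$.

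In characteristic zero this has been done. Cox, De Visscher and Martin found the blocks \cite{blocks,geom}, and explicit rules for the decomposition numbers were given by Martin \cite{martin} and by Cox and De Visscher \cite{cdv}.

In characteristic $p$, King \cite{king} determined the limit of the blocks as $n\to\infty$ and constructed homomorphisms which show that certain decomposition numbers are non-zero, leaving their general computation open. Explicit rules have since been found by Shalile \cite{shalile} for $p>n$, and by Li and Tange \cite{litange} when $p$ exceeds the hook lengths involved.

In general, Donkin and Tange \cite{dt} identify the decomposition numbers with multiplicities in tilting modules, and Riche and Williamson \cite{rw,smith} express such multiplicities by $p$-Kazhdan--Lusztig polynomials. These polynomials are defined by sheaves, and no combinatorial description of them is known. Williamson \cite{explosion} showed that they can differ from the ordinary Kazhdan--Lusztig polynomials for very large $p$, and so disproved James's conjecture for $S_n$. That result excludes one formula. It leaves open whether a more elaborate one might be correct.

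In this paper we show that, under a standard hypothesis of complexity theory, there is no such formula. Let $f$ be \emph{any} function with values in $\mathbb{N}$ that is computable in polynomial space. From an input $s$ we construct, in polynomial time, a prime $p$ and partitions $\lambda,\mu,\lambda',\mu'$ of an integer $n<p^{1+\varepsilon}$ such that
\[ [S^{\lambda}:D^{\mu}]-[S^{\lambda'}:D^{\mu'}]=4f(s) \]
in characteristic $p$. With a matching upper bound, this shows that computing decomposition numbers is $\PSPACE$-complete, both for the Brauer algebra and for the symmetric group. Ordinary Kazhdan--Lusztig polynomials, Littlewood--Richardson coefficients and signed counts of tableaux all lie in the class $\GapP$, and so do sums of products of them. Decomposition numbers do not, unless $\PP=\PSPACE$. The prime is part of the input in these statements. For $p$-Kazhdan--Lusztig polynomials we obtain hardness for each fixed $p\geq5$.

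The proof attaches a Schubert variety to a bipartite graph, in such a way that a $p$-Kazhdan--Lusztig polynomial is the Hilbert series of an explicit commutative algebra. Using an Euler class to detect summands of a direct image is an idea of Williamson \cite{euler}. Our smallest example is the singularity of Kashiwara and Saito \cite{ks}, which was generalised in another direction by McNamara \cite{mcnamara}. We also use Valiant's method of encoding circuits by permanents \cite{valiant}, and the reversible simulation of Lange, McKenzie and Tapp \cite{lmt}. The closest hardness results that we know concern ordinary characters of $S_n$ \cite{ipp} and dimensions of spaces of partial derivatives \cite{gkpt}. We know of no earlier result of this kind for decomposition numbers.

Section 2 fixes notation and collects the results that we quote. Section 3 introduces networks and uses them to encode Boolean circuits. In Section 4 we realise networks inside Schubert varieties. Section 5 contains the main result (Theorem \ref{thm:main}) and its consequences.

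\section{Preliminaries}

Unless we say otherwise, $p$ is a prime and $k=\bbf_p$.

\subsection*{Parity sheaves}

We use complexes of sheaves of $k$-vector spaces on partial flag varieties of $GL_N(\bbc)$, stratified by Schubert cells. The following facts hold for any field $k$; see \cite[Sections 2 and 4.1]{jmw} and \cite{wb}.
\begin{itemize}
\item[(P1)] Each Schubert variety is the support of a unique indecomposable parity complex which is the constant sheaf $k$ on its open cell. Every parity complex is a direct sum of shifts of these. The restriction of one of them to an open union of cells is indecomposable or zero.
\item[(P2)] Direct and inverse images along projections between partial flag varieties preserve parity complexes. Inverse images also preserve their indecomposability.
\end{itemize}
For $w\in S_N$ let $\cE_w$ be the indecomposable parity complex on the Schubert variety of $w$ in the full flag variety. The \emph{$p$-Kazhdan--Lusztig polynomial} is
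\[ \pP_{x,w}(q)=\sum_i\dim\mathcal{H}^{2i}(\cE_w)_x\,q^i. \]
With $k=\mathbb{Q}$ we obtain the ordinary polynomial $P_{x,w}$. The same definition applies to affine Weyl groups, using affine flag varieties.

\subsection*{Modular representation theory of the symmetric group}

Let $S^\lambda$ be the Specht module of $kS_n$ for $\lambda\vdash n$, and $D^\mu$ the simple module for $p$-regular $\mu$; see \cite{jk}. Let $T(\mu)$ and $\nabla(\lambda)$ be the indecomposable tilting modules and the induced modules for $GL_N$. Let $W_p$ be the affine Weyl group, with its dot action for $\rho=(N-1,\dots,1,0)$.

\begin{thm}[\cite{donkin,erdmann}]\label{thm:de}
If $\lambda,\mu\vdash n$ have at most $N$ parts and $\mu$ is $p$-regular, then $[S^\lambda:D^\mu]=(T(\mu):\nabla(\lambda))$.
\end{thm}

\begin{thm}[\cite{rw}]\label{thm:rw}
Let $p>N\geq3$, let $\nu$ be a weight in the fundamental alcove, and let $y,z\in W_p$ be minimal in their cosets $S_Ny$ and $S_Nz$. Then
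\[ (T(z\cdot\nu):\nabla(y\cdot\nu))=\sum_{u\in S_N}(-1)^{\ell(u)}\,\pP_{uy,z}(1). \]
\end{thm}

We need the following standard consequence. For $p>N$ and $x\in S_N$, let $\lambda_x$ be the partition of $p\binom N2$ with parts
\[ (\lambda_x)_i=(p-1)(N-i)+x^{-1}(i)-1\qquad(1\leq i\leq N). \]
It is $p$-regular and has empty $p$-core.

\begin{propn}\label{prop:transfer}
If $p>N\geq3$ then $[S^{\lambda_x}:D^{\lambda_w}]=\pP_{x,w}(1)$ for all $x,w\in S_N$.
\end{propn}

\begin{proof}
We have $\lambda_x+\rho=p\rho+x(0,1,\dots,N-1)$. These points lie in the $N!$ alcoves around $p\rho$, which are all dominant, and $x=1$ gives the lowest. So there are a weight $\nu$ in the fundamental alcove, a standard parabolic subgroup $W_J\subset W_p$ which we identify with $S_N$, and an element $t$ minimal in $tW_J$, such that $\lambda_x=tx\cdot\nu$.

If $u\neq1$ lies in the finite Weyl group, then every element of $utW_J$ is longer than $t$. Hence $utx\not\leq tw$, and Theorems \ref{thm:de} and \ref{thm:rw} give $[S^{\lambda_x}:D^{\lambda_w}]=\pP_{tx,tw}(1)$. The cells indexed by $tW_J$ form an open subset of the Schubert variety of $tw$. This subset is the product of an affine space with the Schubert variety of $w$, so $\pP_{tx,tw}=\pP_{x,w}$ by (P1).
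\end{proof}

\subsection*{The Brauer algebra}

Let $\delta\in k$. We follow the conventions of \cite{geom,king}. For a partition $\lambda$ of $t\in\{n,n-2,\dots\}$, the cell module $\Delta_n(\lambda)$ is the tensor product of $S^\lambda$ with the span of the partial diagrams having $t$ free nodes. It carries an invariant bilinear form. The simple modules are the quotients $L_n(\mu)$ of $\Delta_n(\mu)$ by the radical of this form, for $p$-regular $\mu$, omitting $\mu=\emptyset$ if $\delta=0$. When $t=n$ these modules are inflated from $kS_n$, so for every $\delta$ we have
\begin{equation}\label{eq:top}
[\Delta_n(\lambda):L_n(\mu)]=[S^\lambda:D^\mu]\qquad(\lambda,\mu\vdash n).
\end{equation}

\subsection*{Complexity classes}

We refer to \cite{ab} for background. Let $\FPSPACE$ be the class of functions from binary strings to $\mathbb{N}$ that a Turing machine can compute in polynomial space, the binary output included. Such a function is \emph{$\PSPACE$-complete} if every problem in $\PSPACE$ can be solved in polynomial time using it as an oracle.

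A function lies in $\#\mathsf{P}$ if it counts objects of polynomial size that can be recognised in polynomial time. This is the usual formal meaning of a combinatorial rule. The class $\GapP$ consists of the differences of two such functions. It is closed under uniform sums of exponentially many terms and uniform products of polynomially many factors \cite{ffk}. The class $\PP$ consists of the sets on which a $\GapP$ function is positive. It is contained in $\PSPACE$, and the containment is believed to be strict.

Throughout, $n$ and $N$ are written in unary, so that a partition is given by its Young diagram. The prime $p$ and the parameter $\delta$ are written in binary.

\section{Network notation}

Let $\Gamma$ be a finite graph without loops, possibly with multiple edges, in which each vertex $v$ has an integer \emph{capacity} $d_v\geq1$. We put
\[ H_\Gamma=k[h_v:v\in\Gamma]/(h_v^{d_v+1}),\qquad E_\Gamma=\prod_{\text{edges }uv}(h_u+h_v)\in H_\Gamma. \]
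Let $\int$ denote the coefficient of the top monomial $\prod h_v^{d_v}$. The \emph{codegree} of a homogeneous element is $\sum d_v$ minus its degree. The \emph{slack} of a set $P$ of vertices is
\[ \sigma(P)=\sum_{v\in P}d_v-\#\{\text{edges with both ends in }P\}. \]
Thus $E_\Gamma$ has codegree $\sigma(\Gamma)$.

\begin{definition}
We call $\Gamma$ a \emph{network} if it is bipartite, with \emph{left} and \emph{right} vertices, has no isolated vertex, and has at most two edges between any two vertices. Its \emph{subdivision} $\hat\Gamma$ is obtained by replacing each edge, with left end $u$ and right end $v$, by a \emph{middle} vertex $e$ of capacity $1$ and two arrows $u\to e\to v$. The \emph{size} of $\Gamma$ and the \emph{algebra} of $\Gamma$ are
\[ N=\sum_{v\in\hat\Gamma}(d_v+1),\qquad A_\Gamma=H_{\hat\Gamma}/(E_{\hat\Gamma}). \]
\end{definition}

The coefficient of $h_e$ in $(h_u+h_e)(h_e+h_v)$ is $h_u+h_v$, so
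\begin{equation}\label{eq:subdiv}
\int E_{\hat\Gamma}\,g=\int E_\Gamma\,g\qquad\text{for all }g\in H_\Gamma.
\end{equation}

\begin{definition}
A set $P$ of vertices of $\hat\Gamma$ is \emph{pinned} if it is the set of all ends of some set of arrows. Let $E^P$ be the product of $h_u+h_v$ over the arrows $u\to v$ having an end outside $P$, with $h_v$ set to zero for all $v\in P$. The network is \emph{clean} if $E^P=0$ for every pinned set $P$ other than $\emptyset$ and $\hat\Gamma$.
\end{definition}

In the variables outside $P$, the element $E^P$ has codegree $\sigma(\Gamma)-\sigma(P)$. Moreover, if $P$ is pinned and $P_0=P\cap\Gamma$, then every middle vertex of $P$ has a neighbour in $P_0$, and so
\begin{equation}\label{eq:slack}
\sigma(P)=\sigma(P_0)+\#\{\text{edges of }\Gamma\text{ inside }P_0\text{ whose middle vertex is not in }P\}.
\end{equation}

\begin{example}\label{ex:ks}
Join two vertices of capacity $1$ by a double edge. Then $N=8$, the subdivision is a square, and
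\[ A_\Gamma=k[h_1,h_2,h_3,h_4]/(h_1^2,h_2^2,h_3^2,h_4^2,\,2h_1h_2h_3h_4). \]
Here $\sigma(\Gamma)=0$ and each non-empty proper pinned set has slack $1$, so $\Gamma$ is clean.
\end{example}

We now explain how to turn linear forms into a network. Take variables of square zero, and linear forms $\ell_1,\dots,\ell_r$ in them with non-negative integer coefficients. Make each variable a right vertex of capacity $1$. Make each form a left vertex, joined to each variable by as many edges as its coefficient, and give it capacity one less than its degree as a vertex. (This degree will always be at least $2$.) The coefficient of $h^{d-1}$ in $\prod_{j=1}^d(h+z_j)$ is $\sum z_j$, so the resulting graph $\Gamma$ satisfies
\begin{equation}\label{eq:forms}
\int E_\Gamma\,g=\int\ell_1\cdots\ell_r\,g
\end{equation}
for each polynomial $g$ in the variables. Its slack is the number of variables minus $r$.

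Large coefficients are removed by the following move.
\begin{itemize}
\item[(M)] Suppose that a form is $\ell+ay$, where $y$ does not occur in $\ell$ and $a\geq3$. Write $a=2a'+a''$ with $a''\in\{1,2\}$. Introduce a new variable $z$, and replace the form by the two forms $\ell+a''y+2z$ and $z+a'y$.
\end{itemize}
The coefficient of $z$ in the product of the two new forms is the old form. So (M) changes neither the slack nor the integrals \eqref{eq:forms}. After $O(\log a)$ moves for each coefficient $a$ we have a network.

Suppose that the graph has a perfect matching. Direct the matched edges towards the variables and all other edges towards the forms. Then the indegree of each vertex is its capacity, so $\sigma(P)$ is the number of edges entering $P$. In (M) we keep the matched edges, and match $z+a'y$ with $z$. The deleted edges from $y$ to the old form are then replaced by directed paths through the two new vertices. We conclude:
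\begin{equation}\label{eq:strong}
\begin{gathered}
\text{if the directed graph is strongly connected, then after any sequence of moves}\\
\text{every non-empty proper set of vertices has positive slack.}
\end{gathered}
\end{equation}

The next lemma is a form of Valiant's theorem on the permanent \cite{valiant}. We write $[z]$ for the operation of taking the coefficient of $z$.

\begin{lemma}\label{lem:valiant}
Let $p$ be odd, and let $\phi:\{0,1\}^m\to\{0,\pm1\}$ be given by a Boolean circuit. One can construct in polynomial time variables of square zero, including $y_{i,b}$ for $1\leq i\leq m$ and $b\in\{0,1\}$, and linear forms $\ell_1,\dots,\ell_r$ over $k$, such that
\[ \int\ell_1\cdots\ell_r\,y_{1,c_1}\cdots y_{m,c_m}=\phi(c)\qquad\text{for all }c\in\{0,1\}^m. \]
The numbers of forms and of variables do not depend on $p$.
\end{lemma}

\begin{proof}
Let $\theta\in k$, let $u,u',v,v',z$ be distinct variables, and put $\xi=v-\frac\theta2v'$. If $M$ and $M'$ are monomials not involving $z$, then
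\begin{align*}
[z]\,(z+\xi)(z-\xi+u)(z-\xi+u')&=uu'-\xi^2=uu'+\theta vv',\\
[z]\,(M+M'z)(zu+\theta vv')&=Mu+\theta M'vv'.
\end{align*}
By induction, any binomial $M_0+\theta M_1$ in coprime monomials of the same degree $d\geq1$ is obtained from a product of $O(d)$ linear forms by taking the coefficients of auxiliary variables. We may therefore use such binomials as well as linear forms.

Assume that the circuit has AND and NOT gates, and two outputs which say whether $\phi(c)\neq0$ and whether $\phi(c)<0$. Take a Boolean unknown for each input. For each AND gate, with input literals $X$ and $Y$, take four further unknowns $I_{ab}$ and the three lists
\[ (I_{00},I_{01},I_{10},I_{11}),\qquad(\neg X,I_{10},I_{11}),\qquad(\neg Y,I_{01},I_{11}). \]
Each of these contains exactly one true literal if and only if, for all $a$ and $b$, the unknown $I_{ab}$ records whether $(X,Y)=(a,b)$. We use $I_{11}$ as the output of the gate. Add one more list, consisting of the first output literal alone. An input $c$ now extends to an assignment with exactly one true literal in each list if and only if $\phi(c)\neq0$, and the extension is unique.

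For each list $K$ take a variable $z_K$, a variable $z_{K,X}$ for each unknown $X$ occurring in $K$, and the linear form $\sum_Xz_{K,X}$. For an unknown $X$ and a value $b$, define a monomial $M_{X,b}$ with one factor for each list $K$ in which $X$ occurs. This factor is $z_K$ if the value $b$ makes the literal in $K$ true, and $z_{K,X}$ otherwise. If $X$ is the $i$th input, we include the further factor $y_{i,1-b}$. Take the binomials $M_{X,0}+M_{X,1}$, changing the sign of the one term which makes the second output literal true.

Multiply all these forms and binomials by $\prod y_{i,c_i}$, and expand the binomials as a sum over assignments. An assignment contributes to the top monomial exactly when its inputs equal $c$ and each list has one true literal. Its contribution is then $\phi(c)$.
\end{proof}

\begin{lemma}\label{lem:core}
Suppose we are given forms $\ell_1,\dots,\ell_r$ as in Lemma \ref{lem:valiant}, with $\phi\neq0$ and $r\geq2$. One can construct in polynomial time a network $C$ of size $O(r(r+m)\log p)$, having the $y_{i,b}$ among its right vertices, such that
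\begin{enumerate}
\item[(a)] $\sigma(C)=m$, and $\int E_C\,y_{1,c_1}\cdots y_{m,c_m}=\phi(c)$ for all $c$;
\item[(b)] $\sigma(Q)>\#\{i:y_{i,0},y_{i,1}\in Q\}$ for every non-empty proper set $Q$ of vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
As $\phi\neq0$, there are $r+m$ variables. Lift every coefficient of every form, including the zero coefficients, to $\{1,\dots,p\}$. Apply (M) until we have a network $C$. Then (a) follows from \eqref{eq:forms}.

For (b), go back to the lifted forms and temporarily add the $m$ forms $y_{i,0}+y_{i,1}$. Match the $i$th of these with $y_{i,0}$, and match $\ell_1,\dots,\ell_r$ with the other variables. Every variable then points to every $\ell_j$ not matched with it, and $y_{i,1}$ reaches $y_{i,0}$ through the added form. So the directed graph is strongly connected. Now apply \eqref{eq:strong} to the union of $Q$ with those added forms whose two variables lie in $Q$. Each such form lowers the slack by one, which gives (b).
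\end{proof}

We need one more piece. Let $p\geq5$, and write $p=\sum_{i=0}^tj_i4^i$ with $0\leq j_i\leq3$ and $j_t\neq0$. Take a path $v_0,v_1,\dots,v_{2t}$, and attach $j_i$ new leaves to $v_{2i}$ for each $i$. Double every edge and give every vertex capacity $2$. Call the result $T$. Add a vertex $a_1$, joined by a single edge to each new leaf, with capacity $\sum j_i\geq2$. Put $a_0=v_0$. This gives a network $G$ of size $O(\log p)$ and slack $2$, in which we take $a_0$ and $a_1$ to be left vertices.

\begin{lemma}\label{lem:port}
The network $G$ has the following properties.
\begin{enumerate}
\item[(a)] In $k$ we have $\int E_Gh_{a_0}^2=1$, $\int E_Gh_{a_0}h_{a_1}=0$ and $\int E_Gh_{v_1}h_{a_1}\neq0$.
\item[(b)] Every non-empty set $Q$ of vertices has $\sigma(Q)\geq2$. The inequality is strict if $Q$ is a proper subset containing $a_0$ and $a_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
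Let $u,u'\in T$, and expand $E_Th_uh_{u'}$. To obtain the top monomial, each double edge must give to either of its two sides a degree equal to $2$ minus the number of $u,u'$ on that side. This can be done in two ways if the double edge separates $u$ from $u'$, and in one way otherwise. Hence $\int E_Th_uh_{u'}=2^{\mathrm{dist}(u,u')}$.

Taking the coefficient of the top power of $h_{a_1}$ turns $E_G$ into $E_T$. It turns $E_Gh_{a_1}$ into $E_T\sum h_u$, where $u$ runs over the new leaves. The three integrals are therefore
\[ 1,\qquad\sum_{i\geq0}j_i2^{2i+1}=2p,\qquad4j_0+\sum_{i\geq1}j_i4^i=p+3j_0. \]
Since $j_0\in\{1,3\}$ and $p\geq5$, this proves (a).

The slack of $Q$ is twice the number of components of $Q\cap T$, plus the number of new leaves outside $Q$ if $a_1\in Q$. As $T$ is the union of the paths from $a_0$ to the new leaves, (b) follows.
\end{proof}

For $I\subseteq\{1,\dots,m\}$, let $\phi_I$ be the matrix of values of $\phi$ whose rows are indexed by $\{0,1\}^I$ and whose columns are indexed by $\{0,1\}^{I^c}$. Taking ranks over $k$, put
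\[ R(\phi)=\sum_I\mathrm{rank}\,\phi_I. \]

\begin{propn}\label{prop:network}
Let $p\geq5$, and let $\phi,\phi':\{0,1\}^m\to\{0,\pm1\}$ be non-zero functions given by Boolean circuits. One can construct in polynomial time clean networks $\Gamma$ and $\Gamma'$ of the same size $N$ such that
\[ \dim A_\Gamma-\dim A_{\Gamma'}=R(\phi')-R(\phi). \]
Moreover $N\leq K\log p$, where $K$ is a polynomial in the sizes of the circuits.
\end{propn}

\begin{proof}
Combine $\phi$ and $\phi'$ into one function with an extra input $c_0$, and apply Lemma \ref{lem:valiant}. Appending the form $y_{0,0}$ gives a list of forms for $\phi$, and appending $y_{0,1}$ gives one for $\phi'$. Lemma \ref{lem:core} gives networks $C$ and $C'$. The two appended forms have the same coefficients up to order, so $C$ and $C'$ have the same number of edges and the same multiset of capacities.

Form $\Gamma$ from $C$ and $m$ copies $G_1,\dots,G_m$ of $G$, by joining the vertex $a_b$ of $G_i$ to $y_{i,b}$ with one edge, for $b=0,1$. Capacities are left unchanged, so $\sigma(\Gamma)=m$. Form $\Gamma'$ from $C'$ in the same way. Then the sizes agree and $\dim H_{\hat\Gamma}=\dim H_{\hat\Gamma'}$. It suffices to show that the ideal $(E_{\hat\Gamma})$ has dimension $R(\phi)$, and that $\Gamma$ is clean.

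Let $t_{i,b}$ be the variable of the middle vertex on the edge from $G_i$ to $y_{i,b}$. Let $D$ consist of $\hat C$ and these $2m$ vertices, so that $\sigma(D)=m$. Put $\alpha_0=E_{\hat G}h_{a_1}$ and $\alpha_1=E_{\hat G}h_{a_0}$, which have codegree $1$ in $H_{\hat G}$. By \eqref{eq:subdiv} and Lemma \ref{lem:port}(a), we have $E_{\hat G}h_{a_0}h_{a_1}=0$, and the map
\begin{equation}\label{eq:onto}
g\longmapsto\Big(\int\alpha_0g,\ \int\alpha_1g\Big)
\end{equation}
from linear forms in $H_{\hat G}$ to $k^2$ is onto. The factors of $E_{\hat\Gamma}$ involving the variables of $\hat G_i$ therefore have product
\begin{equation}\label{eq:factor}
E_{\hat G}(h_{a_0}+t_{i,0})(h_{a_1}+t_{i,1})=\alpha_0t_{i,0}+\alpha_1t_{i,1}+E_{\hat G}t_{i,0}t_{i,1}.
\end{equation}

Since $E_D$ has codegree $m$, only the terms of \eqref{eq:factor} that are linear in the $t_{i,b}$ survive in $E_{\hat\Gamma}$. Taking coefficients of the middle variables gives $\int E_D\prod t_{i,c_i}=\int E_C\prod y_{i,c_i}=\phi(c)$. Hence, with $\tau$ the top monomial of $H_D$,
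\[ E_{\hat\Gamma}=\tau\otimes\sum_c\phi(c)\,\alpha_{c_1}\otimes\dots\otimes\alpha_{c_m}\ \in\ H_D\otimes H_{\hat G}^{\otimes m}. \]
This element is homogeneous in each tensor factor. A monomial kills it unless the monomial has degree $0$ in $H_D$ and degree at most $1$ in each $H_{\hat G_i}$. Consider the monomials which have degree $1$ precisely for $i\in I$. As \eqref{eq:onto} is onto and $\alpha_0,\alpha_1$ are independent, their products with $E_{\hat\Gamma}$ span a copy of the row space of $\phi_I$. Thus the ideal has dimension $R(\phi)$.

Now let $P$ be a non-empty proper pinned set, put $P_0=P\cap\Gamma$, and let $g$ be the number of the $G_i$ that meet $P_0$. We claim that $\sigma(P)>g$. If $P_0=\Gamma$, this follows from \eqref{eq:slack}. Otherwise put $Q=P_0\cap C$ and $Q_i=P_0\cap G_i$, and let $b_i\leq2$ be the number of edges between $Q_i$ and $Q$. Then
\[ \sigma(P_0)-g=\sigma(Q)+\sum_{i:\,Q_i\neq\emptyset}(\sigma(Q_i)-1-b_i). \]
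By Lemma \ref{lem:port}(b) each summand is at least $1-b_i$. It is negative only if $Q_i=G_i$ and $y_{i,0},y_{i,1}\in Q$, and then it equals $-1$. There are three cases.
\begin{itemize}
\item If $Q=\emptyset$, the sum is non-empty and every summand is positive.
\item If $Q=C$, then $\sigma(Q)=m$ and fewer than $m$ summands are negative.
\item Otherwise Lemma \ref{lem:core}(b) applies.
\end{itemize}
In each case $\sigma(P_0)>g$, and \eqref{eq:slack} proves the claim.

It follows that $E^P$ has codegree $m-\sigma(P)<m-g$. On the other hand, $m-g$ of the $\hat G_i$ are disjoint from $P$. By \eqref{eq:factor}, every monomial of $E^P$ has codegree at least $1$ in each of them. Hence $E^P=0$.
\end{proof}

\section{Networks and Schubert varieties}

In this section $k$ is any field. We first lay out the subdivision of a network as a wiring diagram, in which some of the wires touch without crossing. Such diagrams are the pseudoline arrangements with contacts of \cite{pp}.

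\begin{lemma}\label{lem:schedule}
Given a network $\Gamma$, one can find in polynomial time a sequence of total orders on the vertices of $\hat\Gamma$, each obtained from the previous one by swapping two neighbours, such that
\begin{enumerate}
\item[(a)] no pair of vertices is swapped twice;
\item[(b)] for each arrow $u\to v$, the vertex $u$ precedes $v$ in all the orders, and immediately precedes it in at least one.
\end{enumerate}
\end{lemma}

\begin{proof}
Divide the edges of $\Gamma$ into two classes, neither containing parallel edges. Call the corresponding middle vertices \emph{forward} and \emph{backward}. Order the vertices of $\Gamma$ with the left ones first. Insert the forward vertices in groups directly after their left ends, and the backward vertices in groups directly before their right ends. Sort each group by the other ends of its edges. Call this order $O_1$. Define $O_2$ in the same way, with the roles of forward and backward exchanged. Let $O_1'$ and $O_2'$ be obtained from these by reversing every group.

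We pass from $O_1'$ to $O_1$, then to $O_2$, and then to $O_2'$. The middle passage uses a shortest sequence of swaps. In the other two we reverse each group by moving its members, one at a time, next to the vertex at which the group was inserted. This gives (b).

Two vertices in the same group of $O_1$ have different other ends. So they lie in different groups of $O_2$, and have the same relative order in $O_1$ and $O_2$. The same holds with $O_1$ and $O_2$ exchanged, and (a) follows.
\end{proof}

\begin{thm}\label{thm:realise}
Given a network $\Gamma$ of size $N$, one can find in polynomial time permutations $x,w\in S_N$, independent of $k$, with the following property. If $\Gamma$ is clean over $k$, then $\sum_i\dim\mathcal{H}^{2i}(\cE_w)_x\,q^i$ is the Hilbert series of $A_\Gamma$.
\end{thm}

\begin{proof}
For $v\in\hat\Gamma$ put $V_v=\bbc^{d_v+1}$, and let $V=\bigoplus V_v=\bbc^N$. Let $F$ be the variety of tuples $L=(L_v)$, where $L_v\subset V_v$ is a hyperplane if $v$ is a left vertex and a line otherwise. For a middle vertex $L_v$ is both. Thus $F$ is a product of projective spaces, and $H^*(F;k)=H_{\hat\Gamma}$.

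Let $\cN$ be the vector bundle of pairs $(L,\varphi)$, where $\varphi$ assigns to each arrow $a:u\to v$ a map $\varphi_a\in\mathrm{Hom}(V_u/L_u,L_v)$. The line bundle attached to $a$ has first Chern class $-(h_u+h_v)$. Regard each $\varphi_a$ as an endomorphism of $V$. The product of any two of them is zero.

\medskip\noindent\emph{Step 1: a resolution.}
Take the sequence of orders from Lemma \ref{lem:schedule}. Replace each vertex $v$ by two consecutive symbols $v',v''$, of weights $\dim L_v$ and $\dim V_v/L_v$. Carry out each swap of vertices by four swaps of neighbouring symbols, always keeping $v'$ before $v''$. For each arrow $u\to v$ insert one \emph{contact} step, at a moment when $u''$ immediately precedes $v'$. A contact step leaves the order unchanged, and its two symbols have weight $1$. Number all the steps $1,\dots,M$, and say that step $i$ concerns the symbols in positions $j_i$ and $j_i+1$.

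Each $L\in F$ and the order after step $i$ determine a partial flag $\cF^i(L)$ in $V$. Its $j$th member is the sum of the $L_v$ with $v'$ among the first $j$ symbols, and of the $V_v$ with $v''$ among them. Let $Z$ be the variety of sequences $(\cF^0,\dots,\cF^M)$ of flags of these types, such that $\cF^0=\cF^0(L)$ for some $L\in F$, and $\cF^i$ agrees with $\cF^{i-1}$ except possibly in the $j_i$th member. It is a tower of Grassmannian bundles over $F$. Hence it is smooth, projective and irreducible, and
\[ \dim Z=\dim\cN+\kappa,\qquad\kappa=\sum_{\text{swapped pairs }u,v}\dim V_u\dim V_v. \]

Let $\pi:Z\to X$ be the map to a partial flag variety which keeps only the even-numbered members of $\cF^M$. Let $B$ be the standard Borel subgroup for the first order on the $V_v$. Then $\pi$ is $B$-equivariant. By base change, $\pi_*k$ is obtained from a skyscraper sheaf by a sequence of direct and inverse images as in (P2). So it is a parity complex.

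The image of $\pi$ is a Schubert variety. Let $w$ label its preimage in the full flag variety. We find $w$ by following Schubert varieties along the same projections, which only involves sorting segments of a permutation. Let $o\in X$ be the coordinate flag given by the last order on the $V_v$, and let $x$ label any coordinate full flag refining it. Write $\cE$ for the indecomposable parity complex with support $\pi(Z)$. By (P2), we have to compute the stalk of $\cE$ at $o$.

\medskip\noindent\emph{Step 2: a slice.}
Let $U$ be the unipotent group $1+\bigoplus\mathrm{Hom}(V_u,V_v)$, where the sum is over the pairs with $u$ before $v$ in both the first and the last order. Then $\Sigma=Uo\cong U$ is the opposite Schubert cell through $o$. By Lemma \ref{lem:schedule}(a), the Schubert cell $Bo$ has dimension $\kappa$. As usual, there is a subgroup $U'\subset B$, acting simply transitively on $Bo$, such that the action map identifies $U'\times\Sigma$ with an open subset of $X$. Hence $U'\times\pi^{-1}(\Sigma)$ is open in $Z$. If it is non-empty, $\pi^{-1}(\Sigma)$ is therefore smooth and irreducible of dimension $\dim\cN$.

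Given $(L,\varphi)\in\cN$, let $g_i$ be the product of the $1+\varphi_a$ over the contact steps up to step $i$. These elements lie in $U$ by Lemma \ref{lem:schedule}(b). If step $i$ is the contact for $a:u\to v$, then $1+\varphi_a$ preserves every member of $\cF^i(L)$ except possibly the $j_i$th. Indeed the earlier members are killed by $\varphi_a$, and the later ones contain $L_v$. So the flags $g_i\cF^i(L)$ form a point of $Z$, whose image under $\pi$ is
\[ \eta(L,\varphi)=\Big(1+\sum_a\varphi_a\Big)o\in\Sigma. \]
We recover $L$ from $\cF^0$, and $\varphi$ from this image. So we have a closed embedding $\cN\to\pi^{-1}(\Sigma)$, which is an isomorphism by dimension. Therefore $(\pi_*k)|_\Sigma=\eta_*k$.

\medskip\noindent\emph{Step 3: the summands.}
Put $Y=\eta(\cN)$, and identify a point of $Y$ with its tuple $\varphi$. For a pinned set $P$, let $Y_P$ consist of those $\varphi$ for which $P$ is the set of ends of the arrows with $\varphi_a\neq0$. Then $Y_P$ is closed in the open subset $\Omega_P=\bigcup_{P'\supseteq P}Y_{P'}$ of $Y$. Let $i:Y_P\to\Omega_P$ be the inclusion.

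A non-zero $\varphi_a$ determines the subspaces $L_v$ at both ends of $a$. So the fibre of $\eta$ over a point of $Y_P$ is the product of the projective spaces at the vertices outside $P$. Moreover $\eta^{-1}(Y_P)$ is cut out transversally in $\eta^{-1}(\Omega_P)$ by the equations $\varphi_a=0$, for the arrows $a$ having an end outside $P$. Its normal bundle thus has Euler class $\pm E^P$ on each fibre. By base change and the Thom isomorphism, the natural map
\begin{equation}\label{eq:gysin}
i^!\eta_*k\longrightarrow i^*\eta_*k
\end{equation}
acts on the cohomology of each stalk as multiplication by $\pm E^P$.

Let $\cG$ be an indecomposable summand of $\pi_*k$ with $\cG|_\Sigma\neq0$. Choose $P$ maximal such that $\cG$ is non-zero somewhere on $Y_P$. On $\Omega_P$ the complex $\cG$ is then supported on $Y_P$. So \eqref{eq:gysin} is an isomorphism on this summand, and $E^P\neq0$. As $\Gamma$ is clean, either $P=\hat\Gamma$ or $P=\emptyset$.

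The map $\eta$ is a homeomorphism over the connected dense open subset $Y_{\hat\Gamma}$. So exactly one summand has $P=\hat\Gamma$, and it is $\cE$. Since $Y_\emptyset=\{o\}$, we obtain
\[ \eta_*k\cong\cE|_\Sigma\oplus\cG_0, \]
where $\cG_0$ is supported at $o$.

Finally take $P=\emptyset$ in \eqref{eq:gysin}. The map is an isomorphism on $\cG_0$. We claim that it is zero on the cohomology of $\cE|_\Sigma$. Consider the open union of the cells whose closures contain $Bo$. The restrictions and corestrictions of $\cE$ to the contractible cell $Bo$ are sums of shifted constant sheaves. If the claim failed, the product decomposition of Step 2 would show that a shift of the constant sheaf on $Bo$ is a summand of $\cE$ on this open set. This contradicts (P1), as $Y\neq\{o\}$.

Hence the stalk cohomology of $\cE$ at $o$ is the cokernel of multiplication by $E_{\hat\Gamma}$ on $H_{\hat\Gamma}$. This is $A_\Gamma$.
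\end{proof}

For the network of Example \ref{ex:ks}, the variety $Y$ is the Kashiwara--Saito singularity, and the theorem recovers its well-known $2$-torsion. More generally we have the following. The examples of \cite{explosion} give a bound of this shape for infinitely many primes.

\begin{cor}
For every odd prime $p$ there are $N\leq17\log_2p$ and $x,w\in S_N$ with $\pP_{x,w}\neq P_{x,w}$.
\end{cor}

\begin{proof}
Start with the single form $py$, and apply (M) until we have a network $\Gamma$. If this takes $t$ moves then $p\geq2^{t+1}-1$. There are $t+1$ variables and at most $5t+2$ edges, so $N\leq17t+8\leq17\log_2p$. We have $\sigma(\Gamma)=0$. By \eqref{eq:strong} and \eqref{eq:slack}, each $E^P$ with $P\neq\emptyset,\hat\Gamma$ has negative codegree, so $\Gamma$ is clean over every field. By \eqref{eq:subdiv} and \eqref{eq:forms}, $E_{\hat\Gamma}$ is $p$ times the top monomial. Now apply Theorem \ref{thm:realise} over $\bbf_p$ and over $\mathbb{Q}$.
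\end{proof}

\section{The decomposition numbers of the Brauer algebra}

We return to $k=\bbf_p$. It remains to express a computation in polynomial space through the numbers $R(\phi)$. Let $\Pi$ be a permutation of a finite set, and $\epsilon$ a function from that set to $\{\pm1\}$. Call a cycle of $\Pi$ \emph{negative} if the product of $\epsilon$ over it is $-1$.

\begin{lemma}\label{lem:cycles}
Let $f\in\FPSPACE$. From a string $s$ one can construct in polynomial time Boolean circuits for a permutation $\Pi$ of some $\{0,1\}^r$, and for a function $\epsilon:\{0,1\}^r\to\{\pm1\}$, such that there are exactly $2f(s)$ negative cycles.
\end{lemma}

\begin{proof}
We use the Euler tour of \cite{lmt}. Choose $l$, polynomial in $|s|$, with $f(s)<2^l$. Take a deterministic machine running in polynomial space which, for $0\leq j<2^l$, accepts $(s,j)$ if and only if $j\geq f(s)$. We may assume that it has a unique accepting configuration, which has a predecessor and no successor, and that the initial configuration has a successor.

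For each $j$ take a copy of the graph in which every configuration is joined to its successor. Degrees are bounded, and neighbours can be listed in polynomial time. The component of the accepting configuration is a tree. It contains the initial configuration for $(s,j)$ if and only if the machine accepts.

Order the half-edges at each vertex cyclically. Let $\Pi$ send a half-edge to the one which follows its opposite half-edge in this order. Then $\Pi$ preserves components, and acts as a single cycle on the half-edges of each tree. Encode half-edges by strings of a common length $r$, and let $\Pi$ fix all other strings.

For each $j$, put $\epsilon=-1$ on one half-edge at the initial configuration and on one at the accepting configuration. Put $\epsilon=1$ elsewhere. An accepted $j$ gives no negative cycle. Each of the $f(s)$ other values gives two.
\end{proof}

The difficulty in the next lemma is that $R(\phi)$ involves all the matrices $\phi_I$, while we are interested in just one of them and its transpose. We use an intersecting code, in the sense of \cite{cl}, to make the others insensitive to signs.

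\begin{lemma}\label{lem:flatten}
Let $p$ be odd. From circuits for $\Pi$ and $\epsilon$ as above, one can construct in polynomial time circuits for non-zero functions $\phi,\phi':\{0,1\}^m\to\{0,\pm1\}$ such that $R(\phi')-R(\phi)$ is twice the number of negative cycles.
\end{lemma}

\begin{proof}
Put $\Omega=\bbf_2^r\oplus\bbf_2^2$. Replace $\Pi$ by the permutation
\[ (a,00)\mapsto(a,01)\mapsto(a,10)\mapsto(a,11)\mapsto(\Pi a,00) \]
of $\Omega$. Give $(a,00)$ the sign $\epsilon(a)$, and all other points the sign $1$. The number of negative cycles is unchanged.

Define a linear map $\gamma:\Omega\to\bbf_2^l$ by taking as coordinates all the functions $(a,b)\mapsto\chi(a)+\psi(b)$. Here $\chi$ is a sum of at most two coordinates of $a$, and $\psi$ is a non-zero linear form on $\bbf_2^2$. Each coordinate of $\gamma$ is non-constant on each cycle of $\Pi$.

We claim that for any non-zero $(a,b),(a',b')\in\Omega$, some coordinate of $\gamma$ equals $1$ on both. If $b,b'\neq0$, take $\chi=0$ and a suitable $\psi$. If $b=0\neq b'$, choose $\chi$ with $\chi(a)=1$, and then $\psi\neq0$ with $\psi(b')=1+\chi(a')$. If $b=b'=0$, take for $\chi$ a coordinate equal to $1$ on both $a$ and $a'$ if there is one. Otherwise take the sum of a coordinate equal to $1$ on $a$ and one equal to $1$ on $a'$. This proves the claim. It follows that, however the coordinates of $\gamma$ are divided into two sets, one of the sets is injective on $\Omega$.

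Put $m=2l$, and define
\[ \phi'(\gamma(\omega),\gamma(\omega))=1,\qquad\phi'(\gamma(\omega),\gamma(\Pi\omega))=-\epsilon(\omega)\qquad(\omega\in\Omega), \]
with $\phi'=0$ elsewhere. Define $\phi$ in the same way with $\epsilon$ replaced by $1$. Both have circuits of polynomial size, and they have the same support.

Let $I_0=\{1,\dots,l\}$. The non-zero part of $\phi'_{I_0}$ has a diagonal block for each cycle of $\Pi$. This block is invertible if the cycle is negative, and has corank $1$ otherwise. So for $I=I_0$ and for $I=I_0^c$, the difference $\mathrm{rank}\,\phi'_I-\mathrm{rank}\,\phi_I$ is the number of negative cycles.

For any $I$, let $\cG_I$ be the bipartite graph on the rows and columns of $\phi_I$ whose edges are the non-zero entries. If $\cG_I$ is a forest, then $\phi'_I$ is obtained from $\phi_I$ by rescaling rows and columns, and the ranks agree. So it suffices to show that $\cG_I$ is a forest for $I\neq I_0,I_0^c$.

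The edges of $\cG_I$ are words $(\gamma(\omega),\gamma(\omega'))$. One of $I,I^c$ determines $\omega$, and one of them determines $\omega'$. If the same set determines both, then $\cG_I$ is a disjoint union of stars. Otherwise we may assume that $I$ determines $\omega$ and $I^c$ determines $\omega'$. This gives a map of graphs $\cG_I\to\cG_{I_0}$ which is bijective on edges. Every non-trivial component of $\cG_{I_0}$ is a cycle, so a cycle in $\cG_I$ would map onto a whole component.

Suppose that there is such a cycle, and let $i\in I\setminus I_0$. Two edges in the same row have the same $i$th coordinate, because $i\in I$. Two edges in the same column also do, because they have the same $\omega'$. Then a coordinate of $\gamma$ is constant on a cycle of $\Pi$, which is false. Hence $I\subseteq I_0$. By symmetry $I^c\subseteq I_0^c$, so $I=I_0$.
\end{proof}

Combining Lemmas \ref{lem:cycles} and \ref{lem:flatten} with Proposition \ref{prop:network} and Theorem \ref{thm:realise}, we obtain:

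\begin{thm}\label{thm:pkl}
Let $f\in\FPSPACE$. From a string $s$ and a prime $p\geq5$, one can construct in polynomial time permutations $x,w,x',w'\in S_N$ such that
\[ \pP_{x,w}(1)-\pP_{x',w'}(1)=4f(s). \]
Here $N\leq K\log p$, where $K$ is a polynomial in $|s|$. In particular, for each fixed prime $p\geq5$, computing the $p$-Kazhdan--Lusztig polynomials of symmetric groups is $\PSPACE$-hard.
\end{thm}

We turn to the upper bound.

\begin{propn}\label{prop:upper}
The function $(n,p,\delta,\lambda,\mu)\mapsto[\Delta_n(\lambda):L_n(\mu)]$ lies in $\FPSPACE$.
\end{propn}

\begin{proof}
Let $t\in\{n,n-2,\dots\}$, omitting $t=0$ if $\delta=0$. There is an idempotent $e_t$, a scalar multiple of a diagram with $t$ propagating lines, such that $e_tB_n(\delta)e_t\cong B_t(\delta)$. We have $e_tL_n(\mu)=0$ if $|\mu|>t$, and $e_tL_n(\mu)=D^\mu$ if $|\mu|=t$. For a representative $g$ of each $p$-regular class of $S_t$, let $e_{t,g}\in e_tB_n(\delta)e_t$ be the average of the powers of $g$. These are idempotents, so
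\begin{equation}\label{eq:system}
\dim e_{t,g}\Delta_n(\lambda)=\sum_\mu[\Delta_n(\lambda):L_n(\mu)]\dim e_{t,g}L_n(\mu).
\end{equation}

The matrix of this linear system is square and block triangular. Its diagonal blocks record the dimensions of the fixed spaces of the elements $g$ on the $D^\mu$. All generators of a cyclic subgroup of $S_t$ are conjugate, so these dimensions determine Brauer characters by M\"obius inversion. Since the irreducible Brauer characters are linearly independent, the matrix is invertible over $\mathbb{Q}$.

Let $\mathcal{B}$ be the basis of a cell module given by partial diagrams and standard polytabloids. Then $\dim e_{t,g}L_n(\mu)$ is the rank of the matrix $\langle b,e_{t,g}b'\rangle$, for $b,b'\in\mathcal{B}$. Likewise $\dim e_{t,g}\Delta_n(\lambda)$ is the rank of the matrix expressing the vectors $e_{t,g}b$ in terms of partial diagrams and tabloids. These matrices have $2^{O(n\log n)}$ rows and columns. Each entry is a sum over permutations of terms that are computable in polynomial time, so it is computable in polynomial space.

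Ranks over $\bbf_p$ and determinants over $\mathbb{Z}$ can be computed in space polynomial in $\log p$ and in the logarithm of the length of the input \cite{berkowitz,mulmuley}. We apply these algorithms, recomputing each entry whenever it is needed, and solve \eqref{eq:system} by Cramer's rule. The total space is polynomial.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{thm:main}
Let $f\in\FPSPACE$ and $\varepsilon>0$. From a string $s$ one can construct in polynomial time a prime $p$, an integer $n<p^{1+\varepsilon}$, and $p$-regular partitions $\lambda,\mu,\lambda',\mu'$ of $n$ with empty $p$-core, such that
\[ [\Delta_n(\lambda):L_n(\mu)]-[\Delta_n(\lambda'):L_n(\mu')]=[S^\lambda:D^\mu]-[S^{\lambda'}:D^{\mu'}]=4f(s) \]
for every $\delta\in\bbf_p$. Consequently, computing decomposition numbers is $\PSPACE$-complete, both for Brauer algebras and for symmetric groups. It remains so for principal blocks of symmetric groups with abelian defect groups.
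\end{thm}

\begin{proof}
We may assume that $\varepsilon\leq1$. Let $K$ be as in Theorem \ref{thm:pkl}. By Bertrand's postulate there is a prime $p\geq5$, bounded by a polynomial in $|s|$, with $(K\log p)^2<p^\varepsilon$. We find it by trial division. Theorem \ref{thm:pkl} gives $x,w,x',w'\in S_N$ with $N^2<p^\varepsilon$, and $N\geq3$ since $N$ is the size of a network. Put $n=p\binom N2$, and take the partitions $\lambda_x,\lambda_w,\lambda_{x'},\lambda_{w'}$. The formula follows from Proposition \ref{prop:transfer} and \eqref{eq:top}.

Taking for $f$ the indicator function of a problem in $\PSPACE$ proves hardness. Proposition \ref{prop:upper} and \eqref{eq:top} give the upper bounds. The Sylow $p$-subgroups of $S_n$ are abelian because $n<p^2$.
\end{proof}

\begin{cor}\label{cor:noformula}
Unless $\PP=\PSPACE$, the decomposition numbers of symmetric groups, and so those of Brauer algebras, do not lie in $\GapP$. The same holds for the function $(x,w)\mapsto\pP_{x,w}(1)$, for each fixed prime $p\geq5$.
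\end{cor}

\begin{proof}
Suppose that one of these functions lies in $\GapP$. Let $f$ be the indicator function of a problem in $\PSPACE$. By Theorem \ref{thm:main} or Theorem \ref{thm:pkl} we have $4f\in\GapP$, so the problem lies in $\PP$.
\end{proof}

Unwinding the usual recursions writes each coefficient of an ordinary Kazhdan--Lusztig polynomial as a signed sum over chains in the Bruhat order; see for instance \cite{brenti}. So these coefficients lie in $\GapP$. Corollary \ref{cor:noformula} therefore excludes, under the same hypothesis, every uniform expression for decomposition numbers as a sum of products of polynomially many Kazhdan--Lusztig and Littlewood--Richardson coefficients of polynomial rank. The sum may have exponentially many terms and arbitrary signs.

Applying Theorem \ref{thm:main} to the function in Proposition \ref{prop:upper} gives an unconditional reduction of the problem for the Brauer algebra to the problem for the symmetric group.

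\begin{cor}
Given $n,p,\delta,\lambda,\mu$, one can construct in polynomial time two decomposition numbers of a symmetric group, in a suitable characteristic, whose difference is $4[\Delta_n(\lambda):L_n(\mu)]$.
\end{cor}

\begin{rem*}
The prime in Theorem \ref{thm:main} grows with the input, because Proposition \ref{prop:transfer} requires $p>N$. We have not proved that the decomposition numbers of $B_n(\delta)$ or $S_n$ are $\PSPACE$-hard for a single fixed prime, although Theorem \ref{thm:pkl} makes this plausible.
\end{rem*}

\begin{thebibliography}{99}

\bibitem{brauer} R. Brauer, \emph{On algebras which are connected with the semisimple continuous groups}, Ann. of Math. (1937), \textbf{38}, 857--872.

\bibitem{gl} J. J. Graham and G. I. Lehrer, \emph{Cellular algebras}, Invent. Math. (1996), \textbf{123}, 1--34.

\bibitem{blocks} A. Cox, M. De Visscher and P. Martin, \emph{The blocks of the Brauer algebra in characteristic zero}, Represent. Theory (2009), \textbf{13}, 272--308.

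\bibitem{geom} A. Cox, M. De Visscher and P. Martin, \emph{A geometric characterisation of the blocks of the Brauer algebra}, J. London Math. Soc. (2009), \textbf{80}, 471--494.

\bibitem{martin} P. Martin, \emph{The decomposition matrices of the Brauer algebra over the complex field}, Trans. Amer. Math. Soc. (2015), \textbf{367}.

\bibitem{cdv} A. Cox and M. De Visscher, \emph{Diagrammatic Kazhdan--Lusztig theory for the (walled) Brauer algebra}, J. Algebra (2011), \textbf{340}.

\bibitem{king} O. King, \emph{The blocks of the Brauer algebra in characteristic $p$}, arXiv:1211.6303.

\bibitem{shalile} A. Shalile, \emph{Decomposition numbers of Brauer algebras in non-dividing characteristic}, J. Algebra (2015), \textbf{423}.

\bibitem{litange} H. Li and R. Tange, \emph{A combinatorial translation principle and diagram combinatorics for the symplectic group}, arXiv:2011.03606.

\bibitem{dt} S. Donkin and R. Tange, \emph{The Brauer algebra and the symplectic Schur algebra}, Math. Z. (2010), \textbf{265}.

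\bibitem{rw} S. Riche and G. Williamson, \emph{Tilting modules and the $p$-canonical basis}, Ast\'erisque (2018), \textbf{397}.

\bibitem{smith} S. Riche and G. Williamson, \emph{Smith--Treumann theory and the linkage principle}, Publ. Math. IH\'ES (2022), \textbf{136}.

\bibitem{explosion} G. Williamson, \emph{Schubert calculus and torsion explosion}, with an appendix by A. Kontorovich, P. J. McNamara and G. Williamson, J. Amer. Math. Soc. (2017), \textbf{30}, 1023--1046.

\bibitem{euler} G. Williamson, \emph{On torsion in the intersection cohomology of Schubert varieties}, J. Algebra (2017), \textbf{475}.

\bibitem{ks} M. Kashiwara and Y. Saito, \emph{Geometric construction of crystal bases}, Duke Math. J. (1997), \textbf{89}, 9--36.

\bibitem{mcnamara} P. J. McNamara, \emph{Non-perverse parity sheaves on the flag variety}, preprint, 2018.

\bibitem{valiant} L. G. Valiant, \emph{The complexity of computing the permanent}, Theoret. Comput. Sci. (1979), \textbf{8}, 189--201.

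\bibitem{lmt} K.-J. Lange, P. McKenzie and A. Tapp, \emph{Reversible space equals deterministic space}, J. Comput. System Sci. (2000), \textbf{60}, 354--367.

\bibitem{ipp} C. Ikenmeyer, I. Pak and G. Panova, \emph{Positivity of the symmetric group characters is as hard as the polynomial time hierarchy}, Int. Math. Res. Not. (2024).

\bibitem{gkpt} I. Garc\'ia-Marco, P. Koiran, T. Pecatte and S. Thomass\'e, \emph{On the complexity of partial derivatives}, Proceedings of STACS 2017.

\bibitem{jmw} D. Juteau, C. Mautner and G. Williamson, \emph{Parity sheaves}, J. Amer. Math. Soc. (2014), \textbf{27}, 1169--1212.

\bibitem{wb} G. Williamson, \emph{Modular intersection cohomology complexes on flag varieties}, with an appendix by T. Braden, Math. Z. (2012), \textbf{272}.

\bibitem{jk} G. D. James and A. Kerber, \emph{The Representation Theory of the Symmetric Group}, Addison-Wesley, 1981.

\bibitem{donkin} S. Donkin, \emph{On tilting modules for algebraic groups}, Math. Z. (1993), \textbf{212}, 39--60.

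\bibitem{erdmann} K. Erdmann, \emph{Symmetric groups and quasi-hereditary algebras}, in Finite Dimensional Algebras and Related Topics, Kluwer, 1994.

\bibitem{ab} S. Arora and B. Barak, \emph{Computational Complexity: A Modern Approach}, Cambridge University Press, 2009.

\bibitem{ffk} S. Fenner, L. Fortnow and S. Kurtz, \emph{Gap-definable counting classes}, J. Comput. System Sci. (1994), \textbf{48}, 116--148.

\bibitem{pp} V. Pilaud and M. Pocchiola, \emph{Multitriangulations, pseudotriangulations and primitive sorting networks}, Discrete Comput. Geom. (2012), \textbf{48}.

\bibitem{cl} G. Cohen and A. Lempel, \emph{Linear intersecting codes}, Discrete Math. (1985), \textbf{56}, 35--43.

\bibitem{berkowitz} S. J. Berkowitz, \emph{On computing the determinant in small parallel time using a small number of processors}, Inform. Process. Lett. (1984), \textbf{18}, 147--150.

\bibitem{mulmuley} K. Mulmuley, \emph{A fast parallel algorithm to compute the rank of a matrix over an arbitrary field}, Combinatorica (1987), \textbf{7}, 101--104.

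\bibitem{brenti} F. Brenti, \emph{Lattice paths and Kazhdan--Lusztig polynomials}, J. Amer. Math. Soc. (1998), \textbf{11}, 229--259.

\end{thebibliography}
\end{document}
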